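\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

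\begin{document}

\title{Canonical ideals and compact moduli of differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct proper Deligne--Mumford stacks with projective coarse spaces that parametrize reduced curves with a canonical ideal and a differential with prescribed zeros.
In particular, every stratum of holomorphic differentials has a modular compactification by Gorenstein curves on which the zeros remain distinct smooth points and the differential vanishes on no component.
The stability condition depends on a rational parameter and is expressed in terms of Weierstrass gaps and value semigroups.
Crossing a wall exchanges curves with given Weierstrass data for curve singularities with given values.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A curve gives rise to semigroups in two ways, through pole orders at smooth points and through vanishing orders at a singular point.
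Both reflect its duality.
On the local side, Kunz~\cite{Kun70} and Delgado~\cite{Del88} characterized Gorenstein singularities by the symmetry of their value semigroups.
D'Anna~\cite{DAn97} and Korell, Schulze, and Tozzo~\cite{KST19} determined the values of canonical ideals and of duals of fractional ideals in general.

On the global side, Pinkham~\cite{Pin74} compactified the moduli space of pointed curves with one fixed Weierstrass semigroup by deforming the corresponding monomial curve.
St\"ohr~\cite{Sto93} gave a construction by Gorenstein curves in the symmetric case.
Polishchuk~\cite{Pol17} obtained such spaces, and moduli spaces of curves with a nonspecial divisor, as torus quotients of affine schemes related to the Sato Grassmannian.

Chen and Yu~\cite{CY25} extended Pinkham's method to the stratum $\PP\mathcal H(m)$ of smooth curves with a canonical divisor $m_1p_1+\dots+m_np_n$.
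They decomposed it into pieces indexed by quasihomogeneous Gorenstein singularities and compactified each piece separately.
This compactifies a component of the stratum when there is only one piece, as for the hyperelliptic components and some components of small genus.
Genus one had been treated by Smyth~\cite{Smy11} and by Lekili and Polishchuk~\cite{LP19}.

An arbitrary stratum is compactified by the multi-scale differentials of Bainbridge, Chen, Gendron, Grushevsky, and M\"oller~\cite{BCGGM}.
These live on nodal curves and come with level graphs, prong matchings and residue conditions.
Following a conjecture of Ranganathan and Wise, Battistella and Bozlee~\cite{BB24} in the hyperelliptic case and D.~Chen and Q.~Chen~\cite{CC26} in general contracted degenerating families, level by level, to Gorenstein curves.
It is natural to ask whether Gorenstein curves themselves form a proper moduli space containing the whole stratum.

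\medskip

We show that they do, for every stratum.
Using canonical ideals, we prove the same for differentials with poles and arbitrary reduced curves.

An \emph{$m$-curve} is a connected reduced projective curve $C$ of arithmetic genus $g$, with distinct smooth points $p_1,\dots,p_n$ meeting every component, and with an embedding
\[
\omega_C\hookrightarrow\OO_C(m_1p_1+\dots+m_np_n),
\]
given up to a scalar, that is an isomorphism at each $p_i$ (see Definition~\ref{mcurve}).
The section $1$ corresponds to a rational differential.
We call $C$ a \emph{bouquet} if its normalization consists of projective lines, each with one marked point and one pole of this differential.
We attach two numbers $w(C)\le v(C)$ to $C$ (see Definitions~\ref{wdef} and \ref{vdef}).
The first is a weighted sum of Weierstrass gaps.
The second is infinite unless $C$ is a bouquet, and then it is the analogous sum for the value semigroup at the center of the bouquet.

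Our main result states that, for all but finitely many $\theta\in\QQ$, the $m$-curves with
\[
w(C)<\theta<v(C)
\]
form a proper Deligne--Mumford stack with projective coarse space (see Theorem~\ref{main}).
For $\theta>g$ the condition only excludes bouquets.
If moreover $\sum m_i=2g-2$, we obtain a proper stack that contains $\PP\mathcal H(m)$ as an open substack and consists of Gorenstein curves with
\[
\omega_C\cong\OO_C(m_1p_1+\dots+m_np_n)
\]
(see Corollary~\ref{gor}).
Thus every degenerating family of holomorphic differentials has a unique stable Gorenstein limit.
Decreasing $\theta$ gives a chain of projective birational models.
For $n=1$, each wall replaces curves with Weierstrass semigroup $\Gamma$ by singularities with value semigroup $\Gamma$ (see Proposition~\ref{wall} and Example~\ref{one}).

As with stable maps, we do not assert that the smooth curves are dense.
Their closure is a compactification in the strict sense.
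For differentials with poles, the moduli problem fixes the total pole order only, and strata with given pole orders are likewise compactified by their closures.

The main tool is the Krichever map (see \cite{SW85,MP99,Pol17}).
The idea of combining it with canonical formal parameters and a torus quotient is Polishchuk's, and the weights of our torus are those of Chen and Yu (see also \cite{TV26}).
We use the parameters in which the differential is a monomial.
Then the canonical ideal is encoded by a closed condition
\[
W^\perp\subset W\varphi
\]
on the ring $W$ of functions on the punctured curve, in the spirit of Mumford's treatment of theta characteristics~\cite{Mum71}.
We prove that this cuts out a closed subscheme of finite type of the \emph{entire} Sato Grassmannian (see Theorem~\ref{quot}).
All Weierstrass types can therefore be handled by a single quotient.

\section{Preliminaries}

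All rings and schemes are over $\CC$.
We fix integers $g,n\ge1$ and $m=(m_1,\dots,m_n)\in\NN^n$, where $0\in\NN$, such that
\[
b:=m_1+\dots+m_n-(2g-2)\ge0.
\]
We set $a_i:=m_i+1$.

\subsection{Curves with a canonical ideal}\label{curves}

Let $S$ be a locally Noetherian scheme.
By a \emph{pointed curve} over $S$ we mean a flat proper morphism $\pi\colon C\to S$ with disjoint sections $p_1,\dots,p_n$ in its smooth locus, such that $P:=\sum p_i$ is relatively ample and the geometric fibers are reduced of pure dimension one with $\chi(\OO)=1-g$.
The fibers may be disconnected.

The fibers are Cohen--Macaulay, so there is a relative dualizing sheaf $\omega_{C/S}$.
It is flat over $S$, commutes with base change, and agrees with $\Omega^1_{C/S}$ near $P$.
If $S=\Spec A$, then the trace pairing identifies $H^0(\omega_{C/S}(dP))$ with the $A$-dual of $H^1(\OO_C(-dP))$.
On classes represented by principal parts along $P$, this pairing is the sum of the residues, up to a universal sign (see \cite[\S5.1 and App.~A]{Con00}).

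\begin{dfn}\label{mcurve}
An \emph{$m$-curve} over $S$ is a pointed curve with connected geometric fibers, together with a line bundle $L$ on $S$ and a homomorphism
\[
\iota\colon\omega_{C/S}\to\OO_C\Bigl(\sum m_ip_i\Bigr)\otimes\pi^*L
\]
that is an isomorphism along $P$.
We denote the stack of $m$-curves by $\M$.
We write $\psi_i:=p_i^*\omega_{C/S}$, so that $L\cong\psi_i^{\otimes a_i}$.
The classes of $L$ and of $\det\pi_*\omega_{C/S}$ are denoted by $\eta$ and $\lambda$.
\end{dfn}

\begin{rmk}\label{basic}
Let $S=\Spec\CC$, and trivialize $L$.
\begin{enumerate}[(a)]
\item Since $\omega_C$ is torsion free and $P$ meets every component, $\iota$ is injective.
Its image is a canonical ideal in each local ring of $C$.
By Riemann--Roch its cokernel has length $b$.
\item The rational differential $\iota^{-1}(1)$ has order $m_i$ at $p_i$.
A smooth $m$-curve is the same as a curve with a differential, up to a scalar, with these orders and no further zeros.
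Its poles have total order $b$.
\item If $b=0$, then $\iota$ is an isomorphism and $C$ is Gorenstein.
By flatness the same holds over any base.
\end{enumerate}
\end{rmk}

The differential provides formal parameters that are unique up to the one-dimensional diagonalizable group
\[
G:=\{\zeta\in\mathbb G_m^n\mid\zeta_1^{a_1}=\dots=\zeta_n^{a_n}\}.
\]
We denote its identity component by $G^\circ$ and its character $\zeta\mapsto\zeta_i^{a_i}$ by $\chi$.

\begin{dfn}
A \emph{framing} of an $m$-curve consists of a generator $l$ of $L$ and formal parameters $s_i$ along $p_i$ such that $\iota^{-1}(1\otimes l)=s_i^{m_i}ds_i$ along $p_i$ for all $i$.
\end{dfn}

\begin{lem}\label{framing}
The framings of an $m$-curve over $S$ form a $G$-torsor over $S$.
\end{lem}

\begin{proof}
Locally on $S$, choose $l$ and a parameter $z$ along $p_i$.
Then $\iota^{-1}(1\otimes l)=h(z)z^{m_i}dz$ with $h(0)$ a unit.
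The condition on $s_i$ reads $s_i^{a_i}=a_i\int_0^zh(z)z^{m_i}dz$.
Its solutions correspond to the $a_i$th roots of $h(0)$.
Multiplying $l$ by a unit multiplies all $s_i^{a_i}$ by that unit.
\end{proof}

\subsection{The Sato Grassmannian}\label{sato}

We recall the description by cells (see \cite[\S2]{SW85} and \cite[\S1.1]{Pol17}).
For any ring $A$ set
\[
H:=\prod_{i=1}^nA((s_i)),\quad H_+:=\prod_{i=1}^nA[[s_i]],\quad s:=(s_1,\dots,s_n)\in H.
\]
A \emph{monomial} is an element $s_i^j$ of the $i$th factor.
It has \emph{order} $j$ and \emph{degree} $j/a_i$.
Let $T_-$ be the set of monomials of negative order.
An \emph{index set} is a set $T$ of monomials that differs from $T_-$ by a finite set and satisfies $|T\setminus T_-|-|T_-\setminus T|=1-g$.
Let $H_T\subset H$ consist of the series in which no monomial of $T$ occurs.

The submodules $W$ with $W\oplus H_T=H$ are exactly those with a basis of the form
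\begin{equation}\label{basis}
f_\tau=\tau+\sum_{\sigma\notin T}c_{\tau\sigma}\sigma,\quad\tau\in T.
\end{equation}
They are the $A$-points of $U_T:=\Spec\CC[c_{\tau\sigma}]$.
Such a $W$ lies in $U_{T'}$ if and only if the minor of $(c_{\tau\sigma})$ with rows $T\setminus T'$ and columns $T'\setminus T$ is a unit.
The cells $U_T$ glue to a scheme $\Gr$.
Up to sign, these minors are the ratios $\Delta_{T'}/\Delta_T$ of the \emph{Pl\"ucker coordinates}, which are sections of a line bundle on $\Gr$, and $U_T=\{\Delta_T\ne0\}$.
In particular,
\begin{equation}\label{ratio}
c_{\tau\sigma}=\pm\Delta_{T'}/\Delta_T\quad\text{for }T'=(T\setminus\{\tau\})\cup\{\sigma\}.
\end{equation}

The group $G$ acts on $\Gr$ by $s_i\mapsto\zeta_is_i$.
We measure weights of $G^\circ$ as rational multiples of $\chi$.
Then $c_{\tau\sigma}$ has weight $\deg\sigma-\deg\tau$, and $\Delta_T$ is a $G$-eigenvector of weight
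\begin{align}\label{weight}
\|T\|&:=\sum_{\tau\in T\setminus T_-}\deg\tau-\sum_{\sigma\in T_-\setminus T}\deg\sigma\\
\nonumber&\phantom{:}=\int_0^\infty\Bigl(|\{\tau\in T\mid\deg\tau>r\}|+|\{\sigma\notin T\mid\deg\sigma<-r\}|\Bigr)dr.
\end{align}
Only finitely many index sets have weight below any given bound.

\section{Coisotropic algebras}

In this section we identify framed $m$-curves with the points of a closed subscheme of $\Gr$ and show that this subscheme is of finite type.

\subsection{The Krichever correspondence}

Let $A$ be any ring, and let $W\in U_T(A)$ be a subalgebra of $H$.
Choose $M\ge1$ such that $s^MH_+\subset H_T\subset s^{-M}H_+$, and set
\[
N:=3M,\quad x:=\sum_{i=1}^nf_{s_i^{-N}}\in s^{-N}+s^{-M}H_+,\quad q:=x^{-1}.
\]
We write $W_d:=W\cap s^{-d}H_+$ and consider the rings
\[
\mathcal R:=A\oplus\bigoplus_{d\ge1}W_{dN}u^d\subset W[u],\qquad V:=\bigcup_{d\ge1}q^dW_{dN}\subset H_+.
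\]

\begin{lem}\label{rees}
The ring $\mathcal R$ is free over $A$ and finite over $A[u,xu]$.
The ring $V$ is finite over $A[q]$, and $V/q^kV=H_+/q^kH_+$ for all $k\ge1$.
\end{lem}

\begin{proof}
For $d\ge M$, the $f_\tau$ with $\tau$ of order at least $-d$ form a basis of $W_d$, and
\begin{equation}\label{dense}
W_d+s^{-M}H_+=s^{-d}H_+.
\end{equation}
Let $d\ge3$ and $f\in W_{dN}$.
Applying \eqref{dense} to $qf$ gives
\[
f\in xW_{(d-1)N}+W_{N+M}\subset xW_{(d-1)N}+W_{(d-1)N}.
\]
Both finiteness claims follow.
By \eqref{dense}, $V$ is dense in $H_+$.
The equality $V\cap q^kH_+=q^kV$ is immediate from the definition of $V$.
\end{proof}

The following correspondence is known for integral curves (see \cite[\S6]{MP99}) and for curves with a nonspecial divisor of degree $g$ supported on $P$ (see \cite[Thm.~B]{Pol17}).
We prove it in the form that we need.

\begin{prp}\label{krich}
Let $S$ be locally Noetherian.
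Sending a pointed curve over $S$ with formal parameters $s_i$ to $W:=\pi_*\OO_{C\setminus P}$ gives a bijection between isomorphism classes of such curves and the $S$-points of $\Gr$ that are subalgebras.
It commutes with base change, and these curves have no non-trivial automorphisms.
\end{prp}

\begin{proof}
We work locally on $S=\Spec A$.
Let $C$ be given.
For $D=\sum d_ip_i$ set $H(D):=\prod s_i^{-d_i}A[[s_i]]$.
As $C\setminus P$ is affine, there is an exact sequence
\begin{equation}\label{cech}
0\to H^0(\OO_C(D))\to W\to H/H(D)\to H^1(\OO_C(D))\to0.
\end{equation}
The sheaf $\OO_C(-P)$ has no sections on any fiber, and hence none on $C$.
So $W$ embeds in $H$, and
\begin{equation}\label{nopos}
W\cap sH_+=0.
\end{equation}
For $d\gg0$ we have $W+s^{-d}H_+=H$, and $W_d$ is projective of rank $nd+1-g$ and commutes with base change.
The map $W_d\to s^{-d}H_+/sH_+$ is injective on all fibers.
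Locally its image therefore has a complement spanned by monomials.
This shows that $W$ is a point of $\Gr$, compatibly with base change.

Conversely, let $W\in U_T(A)$ be a subalgebra, and set $C:=\Proj\mathcal R$.
By Lemma~\ref{rees}, $C$ is flat and projective over $A$.
It is covered by $\{u\ne0\}=\Spec W$ and $\{xu\ne0\}=\Spec V$, and its completion along $\{u=0\}$ is given by $H_+$.
This provides disjoint sections $p_i$ in the smooth locus with formal parameters $s_i$, and $\{u=0\}=NP$ is ample.
For any field $\kappa$ over $A$, the basis \eqref{basis} shows that $W\otimes_A\kappa$ embeds in $\prod\kappa((s_i))$.
So it is reduced, and it is finite and torsion free over $\kappa[x]$.
Hence the geometric fibers are reduced of pure dimension one.
By \eqref{cech} they have $\chi(\OO)=1-g$.

A pointed curve is canonically the Proj of the section ring of the ample divisor $NP$.
The two constructions are therefore mutually inverse, and an automorphism that fixes the parameters is trivial.
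In particular, the local constructions glue.
\end{proof}

\subsection{Compatibility with duality}

Let $\Res\colon H\,ds\to A$ be the sum of the $n$ residues.
We set
\[
W^\perp:=\{\xi\in H\,ds\mid\Res(W\xi)=0\},\qquad\varphi:=(s_i^{m_i}ds_i)_{i=1,\dots,n}.
\]
Write $(s_i^j)^*:=s_i^{-j-1}ds_i$.
For $W\in U_T(A)$ the module $W^\perp$ has the basis
\begin{equation}\label{dualbasis}
\xi_\sigma=\sigma^*-\sum_{\tau\in T}c_{\tau\sigma}\tau^*,\quad\sigma\notin T.
\end{equation}

\begin{dfn}
We call a point $W$ of $\Gr$ a \emph{coisotropic algebra} if it is a subalgebra of $H$ and $W^\perp\subset W\varphi$.
\end{dfn}

On $U_T$ this means that the series $1$, $f_\tau f_{\tau'}$ and $\xi_\sigma/\varphi$ lie in $W$.
A series $f$ lies in $W$ if and only if it equals the finite sum $\sum_{\tau\in T}[\tau]f\cdot f_\tau$, where $[\tau]f$ denotes the coefficient of $\tau$ in $f$.
These are polynomial equations in the $c_{\tau\sigma}$.
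So the coisotropic algebras form a closed subscheme $Z\subset\Gr$.
It is $G$-stable since $G$ multiplies $\varphi$ by $\chi$.

\begin{lem}\label{dual}
Let $A$ be Noetherian, and let $C$ and $W\in U_T(A)$ correspond under Proposition~\ref{krich}.
Then $W$ is coisotropic if and only if there is a homomorphism $\iota\colon\omega_{C/A}\to\OO_C(\sum m_ip_i)$ whose completion along $P$ sends $\varphi$ to $1$.
Such an $\iota$ is unique, and it is an isomorphism along $P$.
\end{lem}

\begin{proof}
By \eqref{cech}, $H^1(\OO_C(-dP))=H/(W+s^dH_+)$.
The residue pairing identifies the dual of this module with $W^\perp\cap s^{-d}H_+ds$.
By duality (see \S\ref{curves}), expansion along $P$ thus gives
\[
H^0(\omega_{C/A}(dP))=W^\perp\cap s^{-d}H_+ds,\qquad H^0(C\setminus P,\omega_{C/A})=W^\perp.
\]
Any $\iota$ as in the statement is given on $C\setminus P$ by $\xi\mapsto\xi/\varphi$.
Hence it is unique, and its existence implies that $W^\perp\subset W\varphi$.

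Conversely, if this inclusion holds, then $\xi\mapsto\xi/\varphi$ is a $W$-linear map $W^\perp\to W$.
It sends $H^0(\omega_{C/A}(dP))$ to $H^0(\OO_C(dP+\sum m_ip_i))$ for all $d$, and so it defines $\iota$.
Along $p_i$ it sends the generator $ds_i$ to the generator $s_i^{-m_i}$.
\end{proof}

\subsection{Finiteness}

The scheme of all subalgebras in $U_T$ is not of finite type, because the parameters can be changed freely.
Coisotropy removes this freedom.

\begin{prp}\label{finite}
For every index set $T$, the affine scheme $Z\cap U_T$ is of finite type over $\CC$.
\end{prp}

\begin{proof}
Let $A$ be its coordinate ring and $W$ the universal algebra.
We have to show that all $c_{\tau\sigma}$ lie in one finitely generated subalgebra of $A$.
We keep the notation of Lemma~\ref{rees} and set
\[
z:=q^{1/N}\in s(1+s^{2M}H_+).
\]
Then $z_i^j\equiv s_i^j$ modulo $s^MH_+$ for all $j\ge-M$.
So $H_T$ is unchanged if $s$ is replaced by $z$, and $W$ has a basis of the form \eqref{basis} for either system of parameters.
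Call a series \emph{tame} in $s$, or in $z$, if its coefficients in these parameters lie in a finitely generated subalgebra of $A$.

The following holds for either system.
\begin{itemize}
\item[$(*)$] If each element of $W$ is tame, then the coefficients of all $f_\tau$ lie in one finitely generated subalgebra.
\end{itemize}
Indeed, take a finitely generated subalgebra that contains the coefficients of $x$ and of the finitely many $f_\tau$ with $\tau$ of order at least $-M-N$.
If $\tau$ has smaller order, then $\tau':=\tau s^N$ has order less than $-M$, and all monomials in $xf_{\tau'}-\tau$ have larger order than $\tau$.
Hence
\[
f_\tau=xf_{\tau'}-\sum_\rho[\rho](xf_{\tau'})\cdot f_\rho,
\]
where $\rho$ runs over the elements of $T$ of larger order than $\tau$.
Descending induction on the order proves $(*)$.

We first show that each element of $W$ is tame in $z$.
By Lemma~\ref{rees}, the $A[q]$-module $V$ is generated by elements $e_{ij}\equiv z_i^j\pmod q$, for $1\le i\le n$ and $0\le j<N$, and by finitely many elements $v_k\in qV$.
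Choose a finitely generated subalgebra $A_0\subset A$ so large that the $A_0[q]$-span $V_0$ of these generators is a subring and $v_k\in qV_0$ for all $k$.
The $e_{ij}$ form an $A[[q]]$-basis of $H_+$, so the closure of $V_0$ in $H_+$ is the ring
\[
\wh V_0=\bigoplus_{i,j}A_0[[q]]e_{ij}.
\]
In particular, $\wh V_0\cap qH_+=q\wh V_0$.

The ring $\wh V_0$ contains the $i$th primitive idempotent of $\CC^n\subset H_+$, which is the limit of the iterates of $e_{i0}$ under $e\mapsto3e^2-2e^3$.
Set $y:=\sum_ie_{i1}$.
Then $h:=y^N/q$ lies in $\wh V_0\cap(1+zH_+)$.
The binomial series gives $z=yh^{-1/N}\in\wh V_0$.
Thus $\wh V_0$ contains $\prod A_0[[z_i]]$.
The two rings are complete and agree modulo $q$, so they are equal.
Since $V=AV_0$ and $W\subset V[z^{-N}]$, each element of $W$ is tame in $z$.

Now we use coisotropy.
Apply $(*)$ and \eqref{dualbasis} in the parameters $z$.
It follows that $\xi:=\sum_i\xi_{z_i^N}\in W^\perp$ is tame in $z$, with leading term $z_i^{-N-1}dz_i$ in each factor.
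By hypothesis, $\xi=f\varphi$ for some $f\in W$.
The series $f$ is tame in $z$ and has leading coefficient $1$ in each factor.
Hence $\varphi=\xi/f$ is tame in $z$, and so is $s_i=(a_i\int\varphi)^{1/a_i}=z_i+\cdots$.
By inversion of these power series and substitution, each element of $W$ is tame in $s$.
Applying $(*)$ in the parameters $s$ completes the proof.
\end{proof}

We can now describe the stack of $m$-curves.

\begin{thm}\label{quot}
Framed $m$-curves are represented by a $G$-stable closed subscheme $Y\subset\Gr$ of finite type over $\CC$, and $\M\cong[Y/G]$.
\end{thm}

\begin{proof}
By Proposition~\ref{finite}, $Z$ is locally of finite type.
By Proposition~\ref{krich} it carries a pointed curve.
In a flat proper family with geometrically reduced fibers, $h^0(\OO)$ is locally constant (see \cite[7.8.6 and 7.8.7]{EGA}).
So the locus $Y\subset Z$ of connected fibers is open and closed.
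It represents framed $m$-curves by Proposition~\ref{krich} and Lemma~\ref{dual}.
Lemma~\ref{framing} then gives $\M\cong[Y/G]$.

For an $m$-curve over $\CC$, the sheaf $\omega_C(-\sum a_ip_i)$ embeds in $\OO_C(-P)$, which has no sections.
By duality,
\begin{equation}\label{vanish}
H^1\Bigl(\OO_C\Bigl(\sum a_ip_i\Bigr)\Bigr)=0.
\end{equation}
With \eqref{cech} and \eqref{nopos}, it follows that $W\in U_T$ for some $T$ with $sH_+\subset H_T\subset H(\sum a_ip_i)$.
There are finitely many such $T$, so $Y$ is of finite type.
\end{proof}

\section{Weights}

Let $C$ be an $m$-curve over $\CC$, and let $W\in Y$ be the point defined by a framing.
In this section we compute the extreme weights of the non-zero Pl\"ucker coordinates of $W$.
We fix a total order on the monomials that refines the degree.

\subsection{Weierstrass gaps}

The smallest weight is determined by the pole orders along $P$.
The filtration below is the one used in \cite{CY25}.

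\begin{dfn}\label{wdef}
For real $r\ge0$ set $D_r:=\sum\lfloor a_ir\rfloor p_i$.
We define
\[
w(C):=\int_0^\infty h^1(\OO_C(D_r))\,dr.
\]
\end{dfn}

The integrand is at most $g$, and it vanishes for $r\ge1$ by \eqref{vanish}.
So $w(C)\le g$.
If $n=1$, then $a_1w(C)$ is the sum of the Weierstrass gaps at $p_1$.

\begin{prp}\label{min}
We have $\min\{\|T\|\mid\Delta_T(W)\ne0\}=w(C)$.
\end{prp}

\begin{proof}
The space $H(D_r)$ consists of the series whose monomials have degree at least $-r$.
If $W\in U_T$, then the monomials $\sigma\notin T$ of degree less than $-r$ span $H/(W+H(D_r))=H^1(\OO_C(D_r))$.
By \eqref{weight}, $\|T\|\ge w(C)$.

Now let $T$ be the set of smallest monomials of the non-zero elements of $W$.
It contains all monomials of sufficiently negative order and, by \eqref{nopos}, none of positive degree.
Gaussian elimination gives $W\oplus H_T=H$.
For this $T$ the above spanning monomials are linearly independent.
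Indeed, a relation would yield an element of $W$ whose smallest monomial is not in $T$.
Hence $\|T\|=w(C)$.
\end{proof}

\subsection{Value semigroups}

The weights are bounded above only for the following curves.

\begin{dfn}
We call $C$ a \emph{bouquet} if each connected component of its normalization is a projective line that contains exactly one marked point and exactly one pole of $\iota^{-1}(1)$.
\end{dfn}

We set $t_i:=s_i^{-1}$, $B:=\prod\CC[t_i]\subset H$, and $\ol R:=\prod\CC[[t_i]]$.
For $\alpha\in\NN^n$ we write $t^\alpha:=(t_i^{\alpha_i})_i$, and we abbreviate $m+2:=(m_i+2)_i$.

\begin{prp}\label{bouquet}
The following statements are equivalent:
\begin{enumerate}[(i)]
\item The weights $\|T\|$ with $\Delta_T(W)\ne0$ are bounded.
\item $W\subset B$.
\item $C$ is a bouquet.
\end{enumerate}
In this case $t^{m+2}B\subset W$, the points $t_i=0$ of the normalization map to a single point of $C$, and $C$ is smooth elsewhere.
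\end{prp}

\begin{proof}
Assume (i), and choose $T$ of maximal weight with $W\in U_T$.
By \eqref{ratio}, $c_{\tau\sigma}=0$ whenever $\deg\sigma>\deg\tau$.
So $W$ consists of Laurent polynomials whose degrees have a common upper bound.
Since $W$ is closed under taking powers, no monomial of positive degree can occur.
This gives (ii).

Assume (ii).
As $H=B\oplus sH_+$, the space $B/W=H^1(\OO_C(-P))$ has dimension $g+n-1$.
So $B$ is the normalization of $W$.
The normalization of $C$ thus consists of $n$ lines, with $p_i$ at $t_i=\infty$ and $\varphi=-t_i^{-m_i-2}dt_i$.
This gives (iii).
Moreover,
\[
B\,dt=B^\perp\subset W^\perp\subset W\varphi,
\]
and hence $t^{m+2}B\subset W$.
Any $T$ with $W\in U_T$ therefore contains all monomials of $t^{m+2}B$ and none outside of $B$.
This gives (i).
It also follows that $C$ is smooth away from the images of the points $t_i=0$.
If these images were not all equal, then $W/t^{m+2}B$, and hence $W$, would contain a non-trivial idempotent of $B$.
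This is impossible since $C$ is connected.

Finally, assume (iii).
Regular differentials on the normalization are sections of $\omega_C$.
So $\iota^{-1}(1)$ has no zeros on the normalization outside of $P$.
On the $i$th line it has order $m_i$ at $p_i$ and a single pole.
Hence it equals $z^{m_i}dz$ for a global coordinate $z$ vanishing at $p_i$.
Then $s_i$ is a constant multiple of $z$, and (ii) follows.
\end{proof}

We call the distinguished point of a bouquet its \emph{center}.
Its completed local ring is $R=W+t^{m+2}\ol R$.
The \emph{value semigroup} $\Gamma_R\subset\NN^n$ consists of the vectors of $t_i$-orders of the regular elements of $R$.

\begin{dfn}\label{vdef}
For real $r\ge0$ set $\alpha(r):=(\lfloor a_ir\rfloor+1)_i$.
If $C$ is a bouquet, we define
\[
v(C):=\int_0^\infty\dim_\CC\frac{t^{\alpha(r)}\ol R}{R\cap t^{\alpha(r)}\ol R}\,dr.
\]
Otherwise we set $v(C):=\infty$.
\end{dfn}

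For a bouquet, the integrand is non-increasing, equals $g$ at $r=0$, and vanishes for $r\ge1$.
So $v(C)\le g$.

\begin{rmk}
Let $C$ be a bouquet.
\begin{enumerate}[(a)]
\item By \cite[\S4.2]{KST19}, the integrand is the distance between the good semigroup ideals $\alpha(r)+\NN^n$ and $\Gamma_R\cap(\alpha(r)+\NN^n)$.
So $v(C)$ depends only on $m$ and $\Gamma_R$.
If $n=1$, then $a_1v(C)$ is the sum of the gaps of $\Gamma_R$.
\item The canonical ideal $\K\subset R$ defined by $\iota$ has conductor $\K:\ol R=t^{m+2}\ol R$.
Let $\gamma$ be the conductor of $\Gamma_R$ and $K^0$ its normalized canonical ideal.
By \cite[\S\S5.2 and 5.3]{KST19}, the values of $\K$ are $K^0+m+2-\gamma\subset\Gamma_R$.
If $b=0$, then $\Gamma_R$ is symmetric and $\gamma=m+2$.
\end{enumerate}
\end{rmk}

\begin{prp}\label{max}
We have $\sup\{\|T\|\mid\Delta_T(W)\ne0\}=v(C)$.
\end{prp}

\begin{proof}
By Proposition~\ref{bouquet} we may assume that $t^{m+2}B\subset W\subset B$.
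The integrand in Definition~\ref{vdef} is then the dimension of
\[
E_r:=t^{\alpha(r)}B/(W\cap t^{\alpha(r)}B),
\]
and $t^{\alpha(r)}B$ is spanned by the monomials of degree less than $-r$.
If $W\in U_T$, then $T$ has no monomial of positive degree, and the $\sigma\notin T$ of degree less than $-r$ are linearly independent in $E_r$.
By \eqref{weight}, $\|T\|\le v(C)$.

Let $T$ be the set of largest monomials of the non-zero elements of $W$.
Gaussian elimination in $B/t^{m+2}B$ shows that $W\in U_T$ and that these $\sigma$ span $E_r$.
Hence $\|T\|=v(C)$.
\end{proof}

Both weights are realized by degenerations.
We call $C$ \emph{homogeneous} if $W$ is fixed by $G^\circ$, that is, graded by the degree.

\begin{lem}\label{limits}
The curve $C$ is homogeneous if and only if $w(C)=v(C)$.
In general, the lowest degree forms of the elements of $W$ span the algebra of a homogeneous $m$-curve $C_{\min}$ with $w(C_{\min})=w(C)$.
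If $C$ is a bouquet, then the highest degree forms define a homogeneous $m$-curve $C_{\max}$ with $w(C_{\max})=v(C)$.
Both algebras lie in the closure of $G^\circ W$.
\end{lem}

\begin{proof}
By \eqref{ratio}, $W$ is fixed if and only if its non-zero Pl\"ucker coordinates all have the same weight.
The first claim thus follows from Propositions~\ref{min} and \ref{max}.

Let $W\in U_T$ with $\|T\|$ minimal.
Then $c_{\tau\sigma}=0$ for $\deg\sigma<\deg\tau$.
So the closure of $G^\circ W$ in $U_T$ contains the fixed point obtained by setting $c_{\tau\sigma}=0$ for all $\deg\sigma\ne\deg\tau$.
This is the span of the lowest degree forms.
It has weight $\|T\|$, and it lies in $Y$ because $Y$ is closed.
The argument for maximal $\|T\|$ is the same.
\end{proof}

\section{Compact moduli}

We now prove the main result, specialize it to holomorphic differentials, and describe its dependence on the stability parameter.

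\subsection{Properness and projectivity}

\begin{dfn}
Let $\theta\in\QQ$.
An $m$-curve $C$ over $\CC$ is \emph{$\theta$-semistable} if $w(C)\le\theta\le v(C)$, and \emph{$\theta$-stable} if both inequalities are strict.
We call $\theta$ a \emph{wall} if $\theta=w(C)$ for some homogeneous $m$-curve $C$.
\end{dfn}

A wall is the weight of an index set and is at most $g$, so there are finitely many walls.
By Lemma~\ref{limits}, semistability and stability agree if $\theta$ is not a wall.

\begin{thm}\label{main}
Let $\theta\in\QQ$.
\begin{enumerate}[(a)]
\item The $\theta$-semistable curves form an open substack $\M^\theta\subset\M$ of finite type.
It has a projective good moduli space $M^\theta$.
\item A positive multiple of $\theta\eta-\lambda$ descends to an ample class on $M^\theta$.
\item If $\theta$ is not a wall, then $\M^\theta$ is a proper Deligne--Mumford stack with coarse space $M^\theta$.
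\item No $\theta>g$ is a wall.
For such $\theta$ the stack $\M^\theta$ consists of all $m$-curves that are not bouquets.
In particular, it contains all smooth $m$-curves.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Set $Y_T:=Y\cap U_T$ and $Y':=\bigcup_{\|T\|\le\theta}Y_T$.
By Propositions~\ref{min} and \ref{max}, the $\theta$-semistable curves correspond to the open subscheme
\[
Y^\theta:=Y'\cap\bigcup_{\|T\|\ge\theta}Y_T.
\]
So $\M^\theta=[Y^\theta/G]$ by Theorem~\ref{quot}.
Choose a finite set $\mathcal T$ of index sets with the following properties:
\begin{enumerate}[(1)]
\item $\mathcal T$ contains every $T$ with $\|T\|\le\theta$.
\item For each such $T$, the ratios $\Delta_{T'}/\Delta_T$ with $T'\in\mathcal T$ generate the coordinate ring of the affine scheme $Y_T$.
\item The unions $\bigcup_{\|T\|\ge\theta}Y_T$ and $\bigcup_{\|T\|>\theta}Y_T$ are unchanged if $T$ is restricted to $\mathcal T$.
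\end{enumerate}
Condition (1) involves finitely many $T$.
Condition (2) can be met by \eqref{ratio}, since $Y_T$ is closed in $U_T$ and of finite type.
Condition (3) can be met since $Y$ is Noetherian.

Let $\PP$ be the projective space with coordinates $\Delta_T$, $T\in\mathcal T$, and the diagonal action of $G$.
Let $\PP'\subset\PP$ be the open subset where some coordinate of weight at most $\theta$ is non-zero.
The Pl\"ucker coordinates define an equivariant morphism $Y'\to\PP'$.
For $\|T\|\le\theta$, the preimage of the chart $\{\Delta_T\ne0\}$ is $Y_T$.
These charts cover $\PP'$, so the morphism is a closed immersion by (2).

Choose $k\ge1$ with $k\theta\in\ZZ$, and linearize $\OO_\PP(k)$ so that the invariant sections of its $d$th power are the forms of character $\chi^{dk\theta}$.
By the Hilbert--Mumford criterion, a point of $\PP$ is semistable if and only if it has a non-zero coordinate of weight at most $\theta$ and one of weight at least $\theta$.
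It is stable, with finite stabilizer, if both inequalities can be made strict (see \cite[Thm.~2.1]{MFK94}).
In particular, $\PP^{ss}\subset\PP'$.
By (3), $Y^\theta=Y'\cap\PP^{ss}$.
So $Y^\theta$ is a closed $G$-stable subscheme of $\PP^{ss}$.

Since $G$ is linearly reductive, $Y^\theta$ has a good quotient $M^\theta$, which is a closed subscheme of the projective scheme $\PP^{ss}\git G$.
It is a good moduli space of $[Y^\theta/G]$ (see \cite[\S13]{Alp13}).

(b) The coordinate $\Delta_T$ is the determinant of $W\to H/H_T$.
By \eqref{cech}, the complex $W\to H/H_+$ computes $R\pi_*\OO_C$, and $\det R^1\pi_*\OO_C$ has class $-\lambda$.
The line spanned by $s_i^j$ descends to $\psi_i^{\otimes j}$ on $\M$.
Comparing $H_T$ with $H_+$, we see that $\Delta_T$ descends to a section of
\[
\det R^1\pi_*\OO_C\otimes\bigotimes_{s_i^j\in T\setminus T_-}\psi_i^{\otimes j}\otimes\bigotimes_{s_i^j\in T_-\setminus T}\psi_i^{\otimes(-j)}.
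\]
This line bundle has rational class $\|T\|\eta-\lambda$.
The linearized bundle in (a) therefore has class $k(\theta\eta-\lambda)$ on $\M^\theta$.
A power of it descends to an ample bundle on the quotient.

(c) If $\theta$ is not a wall, then every curve in $Y^\theta$ satisfies $w<\theta<v$.
By (1) and (3), $Y^\theta$ lies in the stable locus of $\PP$.
There $G$ acts properly, and the quotient is geometric (see \cite[Thm.~1.10 and Cor.~2.5]{MFK94}).
So $\M^\theta$ is a separated Deligne--Mumford stack of finite type with coarse space $M^\theta$.
It is proper because $M^\theta$ is.

(d) We have $w\le g$ for all curves, $v\le g$ for bouquets, and $v=\infty$ for all other curves.
A smooth curve of genus $g\ge1$ is not a bouquet.
\end{proof}

Differentials with poles also yield models of the moduli space of all pointed curves.

\begin{exa}
Let $g\ge2$, $m_i\ge1$ for all $i$, and $\sum m_i=3g-2$.
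Set $D:=\sum m_ip_i$.
In characteristic zero, general points with prescribed multiplicities impose independent conditions on a linear series on a smooth curve.
So $h^0(\omega_C^{\otimes2}(-D+p_i))=0$ for all $i$ on a dense open substack of $\M_{g,n}$.
There, by Riemann--Roch, $\omega_C^{-1}(D)$ has a unique section up to scalars, and this section vanishes at no $p_i$.
Hence $M^\theta$ has an irreducible component birational to $M_{g,n}$ for $\theta>g$.
\end{exa}

\subsection{Gorenstein curves}

Let $b=0$.
The smooth $m$-curves then form the stratum $\PP\mathcal H(m)$ of holomorphic differentials with labeled zeros.
A point of the normalization of a pointed curve is called \emph{special} if it is marked or lies over a singular point.

\begin{cor}\label{gor}
Let $m_1+\dots+m_n=2g-2$.
Consider connected reduced projective Gorenstein curves $C$ of arithmetic genus $g$ with distinct smooth points $p_1,\dots,p_n$ such that
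\begin{enumerate}[(a)]
\item $\omega_C\cong\OO_C(\sum m_ip_i)$,
\item every irreducible component contains a marked point, and
\item some component of the normalization has positive genus or at least three special points.
\end{enumerate}
The families of such curves for which (a) holds locally on the base form a proper Deligne--Mumford stack with projective coarse space.
It contains $\PP\mathcal H(m)$ as an open substack.
\end{cor}

\begin{proof}
By Remark~\ref{basic}, the families satisfying (a) and (b) are the $m$-curves, with $L=\pi_*\omega_{C/S}(-\sum m_ip_i)$.
A local generator of $\omega_C$ at a singular point has a pole on every branch, of order given by the conductor.
So the poles of $\iota^{-1}(1)$ on the normalization are exactly the points over the singular points.
Every rational component carries a marked point and a pole.
Hence (c) fails if and only if $C$ is a bouquet.
The claim follows from Theorem~\ref{main} with $\theta>g$.
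\end{proof}

The valuative criterion turns this into a stable reduction theorem.

\begin{cor}
Let $C$ be a smooth projective curve of genus $g$ over $\CC((\varepsilon))$ with a holomorphic differential with divisor $\sum m_ip_i$, where the $p_i$ are distinct rational points.
After adjoining a root of $\varepsilon$ and rescaling the differential, there is a flat projective model with sections $p_i$ whose special fiber satisfies the conditions of Corollary~\ref{gor}, and on which the differential extends to a section of the dualizing sheaf with divisor $\sum m_ip_i$.
This model is unique up to unique isomorphism.\qed
\end{cor}

\subsection{Relation of the stability conditions}

The two degenerations of Lemma~\ref{limits} describe the two sides of a wall.

\begin{prp}\label{wall}
Let $\theta$ be a wall, and let $\theta_-<\theta<\theta_+$ be such that $[\theta_-,\theta_+]$ contains no other wall.
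Then there are projective morphisms
\[
M^{\theta_+}\longrightarrow M^\theta\longleftarrow M^{\theta_-}
\]
that are isomorphisms over the locus of $\theta$-stable curves.
The remaining points of $M^\theta$ are the homogeneous curves $C_0$ with $w(C_0)=\theta$.
The points of $M^{\theta_+}$ over $C_0$ are the non-homogeneous curves $C$ with $C_{\min}\cong C_0$.
The points of $M^{\theta_-}$ over $C_0$ are the non-homogeneous bouquets $C$ with $C_{\max}\cong C_0$.
\end{prp}

\begin{proof}
By Lemma~\ref{limits}, all finite values of $w$ and $v$ are walls.
So $\M^{\theta_+}$ and $\M^{\theta_-}$ are the open substacks of $\M^\theta$ defined by $w\le\theta<v$ and by $w<\theta\le v$, respectively.
The inclusions induce the two morphisms.
Both substacks contain the $\theta$-stable locus, which is saturated for the quotient map to $M^\theta$.
A curve with $w=\theta$ degenerates within $\M^\theta$ to $C_{\min}$, and one with $v=\theta$ degenerates to $C_{\max}$.
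The orbits of homogeneous curves are finite and hence closed.
The claims follow, since the points of a good quotient correspond to the closed orbits.
\end{proof}

We finish by making this explicit for one marked point.

\begin{exa}\label{one}
Let $n=1$.
A homogeneous algebra has the form $W=\CC[t^k\mid k\in\Gamma]$ for a numerical semigroup $\Gamma$ with $g$ gaps.
The module $W^\perp/\varphi$ is spanned by the $t^{m+1-k}$ with $k\in\ZZ\setminus\Gamma$.
So $W$ is coisotropic if and only if
\[
m+1-k\in\Gamma\quad\text{for all }k\in\ZZ\setminus\Gamma.
\]
For $m=2g-2$ this says that $\Gamma$ is symmetric, and for $m\ge4g-2$ it always holds.
The corresponding wall is the sum of the gaps of $\Gamma$ divided by $m+1$.
When $\theta$ decreases through this wall, the $m$-curves with Weierstrass semigroup $\Gamma$ are replaced by the bouquets with value semigroup $\Gamma$, the monomial curve being excluded on both sides.

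For $g=6$ and $m=10$ the walls are as follows.
\[
\begin{array}{c|cccccc}
\Gamma&\langle6,\dots,10\rangle&\langle5,7,8,9\rangle&\langle4,6,9\rangle&\langle4,5\rangle&\langle3,7\rangle&\langle2,13\rangle\\
\hline
11\theta&26&27&29&30&31&36
\end{array}
\]
For instance,
\[
W=\langle1,\ t^4+t^6,\ t^5-t^7,\ t^8,\ t^9,\ t^{10}\rangle_\CC+t^{12}\CC[t]
\]
is a coisotropic algebra with value semigroup $\langle4,5\rangle$ and Weierstrass semigroup $\langle6,\dots,10\rangle$.
The corresponding bouquet is stable exactly for $26<11\theta<30$.
\end{exa}

\end{document}
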